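\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\e}{\epsilon}
\newcommand{\cHZ}{c_{\mathrm{HZ}}}
\newcommand{\Sp}{\mathrm{Sp}(2n)}

\title[Periodic orbits near degenerate minima]{Periodic orbits on all low energy levels near degenerate minima of analytic Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a real analytic Hamiltonian with an isolated, possibly totally degenerate, local minimum $H(0)=0$. We attach to it a rational ``thickness exponent'' $\kappa$. If $T(\e)$ denotes the shortest period of an orbit of energy $\e$, we show that $\e^{1-\kappa}T(\e)$ always has a limit in $(0,+\infty]$ as $\e\to0^+$. We then give a geometric criterion for this limit to be finite. Under this criterion \emph{every} low energy level carries a periodic orbit, and one orbit per level can be chosen so as to fill an invariant disc. The criterion holds in each of the following cases:
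\begin{enumerate}
\item[(i)] $H$ is comparable, up to constant factors, to a convex function;
\item[(ii)] $H$ is semi-quasihomogeneous, with arbitrary weights;
\item[(iii)] $H$ has quartic growth.
\end{enumerate}
The levels in question need not be of contact type. We also treat high energy levels of polynomial Hamiltonians.
\end{abstract}

\maketitle

\section{Introduction}

The search for periodic motions near an equilibrium is one of the oldest problems of Hamiltonian mechanics (see, for example, \cite{Ginzburg2005, HZ1994, Lyapunov1907, Moser1976, Weinstein1973}).

To fix ideas, let $H$ be a function on a neighborhood of the origin in $\R^{2n}$ with an isolated local minimum $H(0)=0$, and consider the system
\begin{equation}\label{Ham}
\dot z=J\nabla H(z).
\end{equation}
Suppose that the minimum is nondegenerate. Extending Lyapunov's center theorem, Weinstein \cite{Weinstein1973} and Moser \cite{Moser1976} proved that every sufficiently low level of $H$ carries at least $n$ periodic orbits. Without nondegeneracy, even the existence of one orbit on every low level can fail for smooth Hamiltonians. This comes from the counterexamples to the Hamiltonian Seifert conjecture; see \cite{Ginzburg1995} and the discussion in \cite{Ginzburg2005}. The following question remains.

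\medskip
\noindent\emph{If $H$ is real analytic, does every sufficiently low level carry a periodic orbit?}
\medskip

Three kinds of results bear on it. First, Hofer and Zehnder \cite{HZ1987} and Struwe \cite{Struwe1990} found periodic orbits on a dense set of levels and on almost every level, respectively. Their theorems allow a sequence of exceptional levels tending to the minimum. Second, there is no exceptional level if the levels are convex \cite{Weinstein1978}, star-shaped \cite{Rabinowitz1978} or, more generally, of contact type \cite{Viterbo1987}. Near a degenerate analytic minimum, however, it can happen that no level is of contact type; see Example~\ref{NotContact}. Third, the bifurcation theorems of Szulkin \cite{Szulkin1994} and of Dancer and Rybicki \cite{Dancer1999} admit a degenerate Hessian, but require a nonzero imaginary eigenvalue of the linearized system. Such eigenvalues are also present in the extensions of Weinstein's theorem to symplectic Morse--Bott minima \cite{Ginzburg2009, Usher2009}. To our knowledge, the question has been open even for positive quasihomogeneous polynomials.

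We answer it affirmatively for a class of minima that we call \emph{thick}. Roughly speaking, a minimum is thick if every point of $\{H=\e\}$ is the center of an affine symplectic ball that lies in $\{H<2\e\}$ and has capacity comparable to that of $\{H<\e\}$. No assumption is made on the linearized system. Write $u\asymp v$ if $C^{-1}v\le u\le Cv$ for some constant $C$. Each of the following conditions near the origin implies thickness:
\begin{itemize}
\item $H\asymp g$ for some convex function $g$;
\item $H\asymp|\ell_1|^{m_1}+\cdots+|\ell_{2n}|^{m_{2n}}$ for some basis of linear forms $\ell_i$;
\item $H(z)\ge c\|z\|^4$ for some $c>0$;
\item $H\asymp f_1^{2m}+\cdots+f_k^{2m}$, where the $f_i$ are smooth and $\{f_1,f_2\}(0)\ne0$.
\end{itemize}
In particular, for analytic Hamiltonians, quadratic growth can be relaxed to quartic growth in the existence part of Weinstein's theorem. For thick minima we also determine the order of the shortest period, and we obtain an analogue of Lyapunov's invariant disc.

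The proof has two steps. The Hofer--Zehnder capacity gives periodic orbits on a sequence of levels, with a bound on their periods. This bound may tend to infinity. We show that the flow is nevertheless subanalytic over times of that order. The set of levels carrying such orbits is then subanalytic, and a subanalytic subset of $(0,+\infty)$ that accumulates at $0$ contains an interval $(0,\delta)$.

Several ingredients have precedents. Fran\c{c}oise and Pugh \cite{Francoise1986} applied subanalytic finiteness to periodic orbits of bounded period. Rescaling a function on boxes inscribed in its sublevel sets is familiar from the work of Fefferman and Phong; see \cite{Fefferman1983}. John's ellipsoid was used to estimate symplectic capacities by Viterbo \cite{Viterbo2000}.

We do not settle the question for all analytic minima. Some are not thick (Example~\ref{Neck}), and for those our method gives no periodic orbit.

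Section~\ref{Prelim} collects the facts that we need from symplectic and subanalytic geometry. Thickness is introduced in Section~\ref{Thickness}. Section~\ref{Main} contains the main results, and Section~\ref{Examples} is devoted to examples.

\section{Preliminaries}\label{Prelim}

Points of $\R^{2n}$ are written $z=(q,p)$, and $\B_\rho$ is the closed Euclidean ball of radius $\rho$ about the origin. Matrices carry the operator norm. We put
$$J=\begin{pmatrix}0&I\\-I&0\end{pmatrix},\qquad \omega(u,v)=\langle Ju,v\rangle,\qquad \{f,g\}=\langle\nabla f,J\nabla g\rangle.$$
The group $\Sp$ consists of the real matrices $S$ with $SJS^{T}=J$.

\subsection{The Hofer--Zehnder capacity}

\begin{definition}
Let $U\subset\R^{2n}$ be open and nonempty. Consider the smooth functions $K\colon U\to[0,+\infty)$ that vanish on a nonempty open set and equal $\max K$ outside a compact subset of $U$. Such a function is \emph{admissible} if $\dot z=J\nabla K(z)$ has no nonconstant periodic solution of period at most $1$. The \emph{Hofer--Zehnder capacity} $\cHZ(U)$ is the supremum of $\max K$ over all admissible $K$.
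\end{definition}

\begin{theorem}[{\cite[Chapter~3]{HZ1994}}]\label{HZ}
If $U$ embeds symplectically in $V$, then $\cHZ(U)\le\cHZ(V)$. The open ball of radius $r$ and the cylinder $\{q_1^2+p_1^2<r^2\}$ both have capacity $\pi r^2$.
\end{theorem}

\begin{lemma}\label{Ellipsoid}
Let $A$ be an invertible matrix, and define $r>0$ by $r^{-2}=\|A^{-1}JA^{-T}\|$. Then the interior of $A\B_1$ has capacity $\pi r^2$, and $rS\B_1\subset A\B_1$ for some $S\in\Sp$.
\end{lemma}

\begin{proof}
The symplectic normal form of a positive definite quadratic form \cite[Section~1.7]{HZ1994} gives $S\in\Sp$ with
$$\|A^{-1}Sz\|^2=\sum_j\mu_j(q_j^2+p_j^2),\qquad \mu_1\ge\cdots\ge\mu_n>0.$$
The numbers $\pm i\mu_j$ are the eigenvalues of the skew-symmetric matrix $A^{-1}JA^{-T}$, so $\mu_1=r^{-2}$. Hence $\B_r\subset S^{-1}A\B_1\subset\{q_1^2+p_1^2\le r^2\}$, and Theorem~\ref{HZ} applies.
\end{proof}

\begin{theorem}[John \cite{John1948}]\label{John}
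For every compact convex set $D\subset\R^{2n}$ with nonempty interior there are a point $z$ and an invertible matrix $A$ such that $z+A\B_1\subset D\subset z+A\B_{2n}$.
\end{theorem}

\subsection{Subanalytic geometry}

We call a set or a map \emph{definable} if it is globally subanalytic, that is, definable in the structure $\R_{\mathrm{an}}$. Semi-algebraic sets are definable. If a function is analytic on a neighborhood of a compact semi-algebraic set, then its restriction to that set is definable. Any set described from definable sets by finitely many Boolean operations and quantifiers over real variables is definable. For these facts and the next theorem, see \cite{Dries1986, Dries1996}.

\begin{theorem}\label{Tame}
The following statements hold.
\begin{enumerate}
\item[{\rm(i)}] A definable subset of $\R$ is a finite union of points and intervals.
\item[{\rm(ii)}] A definable family of nonempty sets has a definable selection.
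\item[{\rm(iii)}] A definable function on $(0,\delta)$ is given, for small $\e>0$, by a convergent series $\sum_{j\ge j_0}b_j\e^{j/d}$, with $j_0\in\mathbb{Z}$ and $d$ a positive integer.
\end{enumerate}
\end{theorem}

The next lemma is a standard consequence of the two \L ojasiewicz inequalities; see \cite[Section~6]{Bierstone1988}.

\begin{lemma}\label{Loj}
Let $H$ be analytic near $0$, with $H(0)=0$ and $H>0$ on a punctured neighborhood of $0$. There are $R>0$ and an integer $N\ge2$ such that $H$ is analytic near $\B_R$ and
$$H(z)\ge\|z\|^N,\qquad \nabla H(z)\ne0\qquad\text{for all } z\in\B_R\setminus\{0\}.$$
\end{lemma}

\section{Thickness}\label{Thickness}

Unless otherwise stated, $H$, $R$ and $N$ are as in Lemma~\ref{Loj}, and $\e>0$ is small. Put
$$\Omega_\e=\{z\in\B_R \mid H(z)<\e\},\qquad \Sigma_\e=\{z\in\B_R\mid H(z)=\e\},\qquad c(\e)=\cHZ(\Omega_\e).$$
Both sets lie in $\B_{\e^{1/N}}$, so $0<c(\e)<+\infty$. The set $\Sigma_\e$ is a nonempty compact hypersurface without equilibria, and the flow $\varphi^t$ of \eqref{Ham} is defined on it for all times. Let
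$$T(\e)=\inf\{t>0\mid \varphi^t(z)=z \text{ for some } z\in\Sigma_\e\},$$
with $T(\e)=+\infty$ if $\Sigma_\e$ carries no periodic orbit.

\begin{definition}
The \emph{thickness} $a(\e)$ of the level $\Sigma_\e$ is the supremum of $r^2$ over all $r>0$ with the following property: for every $z\in\Sigma_\e$ there is $S\in\Sp$ such that $z+rS\B_1\subset\Omega_{2\e}$.
\end{definition}

By compactness $a(\e)>0$, and Theorem~\ref{HZ} gives
\begin{equation}\label{Lower}
\pi a(\e)\le c(2\e).
\end{equation}
The function $a$ is definable. By Theorem~\ref{Tame}(iii), there is a unique rational number $\kappa$ such that
$$a(\e)\asymp\e^\kappa\qquad\text{as }\e\to0^+.$$
We call $\kappa$ the \emph{thickness exponent} of $H$.

\begin{definition}
The minimum of $H$ is \emph{thick} if $\liminf_{\e\to0^+}c(\e)/a(\e)<+\infty$.
\end{definition}

Thickness of the minimum is not assumed in this section. We first show that the rescalings of $H$ on inscribed ellipsoids, however eccentric, belong to a single compact analytic family.

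\begin{lemma}\label{Family}
Let $M,\rho\ge1$. There exist $\e_0>0$, a compact semi-algebraic set $\Lambda$, a function $G$ analytic near $\B_\rho\times\Lambda$, and a definable map
$$\lambda\colon\{(\e,z,A)\mid 0<\e<\e_0,\ z+A\B_1\subset\Omega_{M\e}\}\longrightarrow\Lambda$$
with the following property. For every $(\e,z,A)$ in the domain of $\lambda$, we have $z+A\B_\rho\subset\B_R$ and
$$H(z+A\xi)=\e\,G\big(\xi,\lambda(\e,z,A)\big)\qquad\text{for all }\xi\in\B_\rho.$$
\end{lemma}

\begin{proof}
On the set $\{\|z\|+\|u\|<R\}$, Taylor's formula reads
$$H(z+u)=\sum_{|\alpha|<N}\frac{\partial^\alpha H(z)}{\alpha!}u^\alpha+\sum_{|\beta|=N}u^\beta\,\Theta_\beta(z,u),$$
where the functions
$$\Theta_\beta(z,u)=\frac{N}{\beta!}\int_0^1(1-s)^{N-1}\partial^\beta H(z+su)\,ds$$
are analytic. Choose $\e_0$ so that $\sigma_0=(M\e_0)^{1/N}$ satisfies $(1+\rho)\sigma_0<R$.

Let $0<\e<\e_0$ and $z+A\B_1\subset\Omega_{M\e}$, and put $\sigma=(M\e)^{1/N}$. For $\xi\in\B_1$ both points $z\pm A\xi$ lie in $\B_\sigma$. Hence $\|z\|\le\sigma$, and $B=A/\sigma$ has norm at most $1$. In particular $z+A\B_\rho\subset\B_R$. For $\xi\in\B_\rho$ we obtain
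\begin{equation}\label{Rescaled}
\frac{H(z+A\xi)}{\e}=P(\xi)+M\sum_{|\beta|=N}(B\xi)^\beta\,\Theta_\beta(z,\sigma B\xi),
\end{equation}
where $P$ is a polynomial of degree less than $N$ whose coefficients are definable functions of $(\e,z,A)$.

Regard the last term of \eqref{Rescaled} as a function of independent variables $(\xi,B,z,\sigma)$. It is analytic near the compact set
$$\|\xi\|\le\rho,\qquad \|B\|\le1,\qquad \|z\|\le\sigma_0,\qquad 0\le\sigma\le\sigma_0,$$
so its absolute value is bounded there by a constant $C_0$. The left side of \eqref{Rescaled} lies in $[0,M]$ for $\xi\in\B_1$. Therefore $|P|\le M+C_0$ on $\B_1$. All norms on the space of polynomials of degree less than $N$ are equivalent, so the coefficient vector of $P$ lies in a fixed closed ball.

Take $\lambda=(P,B,z,\sigma)$, let $\Lambda$ be the product of the four compact ranges just found, and let $G$ be the right side of \eqref{Rescaled}.
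\end{proof}

\begin{lemma}\label{Shrink}
Let $M,\rho\ge1$. There is $\delta>0$ such that the following holds for all small $\e$. If $z+A\B_1\subset\Omega_{M\e}$ and $y\in\Sigma_\e\cap(z+A\B_\rho)$, then $y+\delta A\B_1\subset\Omega_{2\e}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{Family} with $\rho+1$ in place of $\rho$. Let $C\ge1$ bound $\|\nabla_\xi G\|$ on $\B_{\rho+1}\times\Lambda$, and put $\delta=1/(2C)$. Write $y=z+A\xi$ with $\xi\in\B_\rho$. Then $G(\xi,\lambda)=1$, so $G(\cdot,\lambda)\le3/2$ on $\xi+\B_\delta$.
\end{proof}

The following lemma is the central step. Note that the time intervals in it are unbounded when $\kappa<1$.

\begin{lemma}\label{Flow}
There exist $\e_1>0$ and $\tau_0>0$ such that the following statements hold.
\begin{enumerate}
\item[{\rm(i)}] For each $L>0$, the map $(z,t)\mapsto\varphi^t(z)$ is definable on
$$\{(z,t)\mid z\in\B_R,\ 0<H(z)<\e_1,\ 0\le t\le L\,H(z)^{\kappa-1}\}.$$
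\item[{\rm(ii)}] $T(\e)\ge\tau_0\,\e^{\kappa-1}$ for $0<\e<\e_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{Family} with $M=2$ and $\rho=1$. Choose $\e_1\le\e_0$ and $b>0$ such that $a(\e)>b\e^\kappa$ for $0<\e<\e_1$. Let $C\ge1$ bound $\|\nabla_\xi G\|$ and $\|\nabla^2_\xi G\|$ on $\B_1\times\Lambda$, and put $s_0=1/(2C)$.

For $\lambda\in\Lambda$, the solution $\xi(s,\lambda)$ of
$$\frac{d\xi}{ds}=J\nabla_\xi G(\xi,\lambda),\qquad \xi(0)=0,$$
exists and stays in $\B_{1/2}$ for $0\le s\le s_0$. Solutions of analytic equations are analytic in time and parameters. Hence $\xi$ is analytic near $[0,s_0]\times\Lambda$, and so it is definable on this set.

(i) Let $z\in\Sigma_\e$ with $0<\e<\e_1$, and put $r=(b\e^\kappa)^{1/2}$. Since $r^2<a(\e)$, there is $S\in\Sp$ with
\begin{equation}\label{Ball}
z+rS\B_1\subset\Omega_{2\e}.
\end{equation}
Take any such $S$, and put $A=rS$ and $\lambda=\lambda(\e,z,A)$. The curve $y(s)=z+A\xi(s,\lambda)$ satisfies
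$$y'=\e^{-1}AJA^{T}\nabla H(y)=\e^{-1}r^2J\nabla H(y)=b\e^{\kappa-1}J\nabla H(y).$$
Consequently,
\begin{equation}\label{Formula}
\varphi^t(z)=z+rS\,\xi\Big(\frac{t}{b\e^{\kappa-1}},\,\lambda(\e,z,rS)\Big)\qquad\text{for }0\le t\le s_0b\,\e^{\kappa-1}.
\end{equation}
For these $t$, the equality $y=\varphi^t(z)$ holds if and only if there is $S\in\Sp$ satisfying \eqref{Ball} for which $y$ equals the right side of \eqref{Formula}. Since $\e=H(z)$ and $\kappa$ is rational, this is a definable condition on $(z,t,y)$. This proves (i) for $L\le s_0b$.

For arbitrary $L$, fix an integer $k\ge L/(s_0b)$. The flow preserves $H$, so $\varphi^t$ is the $k$-fold composition of the map $\varphi^{t/k}$, to which the previous case applies at each step.

(ii) Suppose that $\varphi^t(z)=z$ with $0<t\le s_0b\,\e^{\kappa-1}$, and let $s=t/(b\e^{\kappa-1})$. By \eqref{Formula}, $\int_0^s\xi'=0$. The number $v=\max_{[0,s]}\|\xi'\|$ is positive, because $z$ is not an equilibrium. As in the classical period estimate \cite{Yorke1969}, we compare the period with the Lipschitz constant. For $u\in[0,s]$,
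$$\|\xi'(u)\|=\Big\|\frac1s\int_0^s\big(\xi'(u)-\xi'(w)\big)\,dw\Big\|\le Csv\le\frac v2.$$
This contradicts the definition of $v$. Thus (ii) holds with $\tau_0=s_0b$.
\end{proof}

By Lemma~\ref{Flow}(ii) and compactness of $\Sigma_\e$, the infimum defining $T(\e)$ is attained whenever it is finite.

The last lemma of this section is the nearby existence argument of Hofer and Zehnder \cite[Chapter~4]{HZ1994}, with the period recorded.

\begin{lemma}\label{Nearby}
For every small $\e$ there is $e\in(\e/2,\e)$ such that $T(e)\le 3c(\e)/\e$.
\end{lemma}

\begin{proof}
Choose a smooth function $\chi\colon\R\to\R$ that vanishes on $(-\infty,\e/2]$, equals $\frac54c(\e)$ on a neighborhood of $[\e,+\infty)$, and satisfies $0\le\chi'\le3c(\e)/\e$. The function $K=\chi\circ H$ on $\Omega_\e$ vanishes near $0$ and equals its maximum outside a compact set. This maximum exceeds $c(\e)$, so $K$ is not admissible.

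Hence $\dot z=\chi'(H(z))J\nabla H(z)$ has a nonconstant solution of some period $t\le1$. It lies on a level $\Sigma_e$ with $\chi'(e)>0$, so $e\in(\e/2,\e)$. After a linear change of time it solves \eqref{Ham} and has period $t\chi'(e)\le3c(\e)/\e$.
\end{proof}

\section{Main results}\label{Main}

Our first theorem holds at every isolated minimum of an analytic Hamiltonian. It says that short periodic orbits on a sequence of levels force short periodic orbits on all low levels.

\begin{theorem}[From a sequence of levels to all levels]\label{Dichotomy}
The limit
$$\tau=\lim_{\e\to0^+}\e^{1-\kappa}\,T(\e)$$
exists in $(0,+\infty]$, and the following statements are equivalent.
\begin{enumerate}
\item[{\rm(i)}] There is a sequence $e_k\to0^+$ with $T(e_k)=O(e_k^{\kappa-1})$.
\item[{\rm(ii)}] $\tau<+\infty$.
\end{enumerate}
If they hold, there are $\delta>0$ and periodic orbits $\gamma_\e\subset\Sigma_\e$ of least period $T(\e)$, for $0<\e\le\delta$, such that
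$$\mathcal D=\{0\}\cup\bigcup_{0<\e\le\delta}\gamma_\e$$
is a definable closed topological disc, which is an analytic surface with boundary away from the origin.
\end{theorem}

\begin{proof}
For $L>0$ let $E_L=\{\e\in(0,\e_1)\mid T(\e)\le L\e^{\kappa-1}\}$. A number $\e\in(0,\e_1)$ belongs to $E_L$ exactly when there are $z\in\Sigma_\e$ and $t\in(0,L\e^{\kappa-1}]$ with $\varphi^t(z)=z$. By Lemma~\ref{Flow}(i), the set $E_L$ is definable. By Theorem~\ref{Tame}(i), some interval $(0,\delta)$ is either contained in $E_L$ or disjoint from it.

It follows that no $L>0$ lies strictly between the lower and upper limits of $\e^{1-\kappa}T(\e)$. So the limit $\tau$ exists, and $\tau\ge\tau_0$ by Lemma~\ref{Flow}(ii). The equivalence of (i) and (ii) is now immediate.

Suppose that $\tau<+\infty$, and fix $L>\tau$. For small $\e$,
$$T(\e)=\min\{t\in(0,L\e^{\kappa-1}]\mid\varphi^t(z)=z\text{ for some }z\in\Sigma_\e\},$$
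so $T$ is definable near $0$. Theorem~\ref{Tame}(ii) gives a definable curve $z(\e)\in\Sigma_\e$ with $\varphi^{T(\e)}(z(\e))=z(\e)$. By Theorem~\ref{Tame}(iii), both $T$ and $z$ are analytic on some interval $(0,2\delta)$. Consider the analytic map
$$\Phi\colon(0,\delta]\times\R/\mathbb{Z}\to\R^{2n},\qquad \Phi(\e,\theta)=\varphi^{\theta T(\e)}(z(\e)).$$
It is injective, since $H\circ\Phi=\e$ and $T(\e)$ is the least period of $z(\e)$. It is an immersion, since $\partial_\theta\Phi$ is nonzero and tangent to $\Sigma_\e$, while $dH(\partial_\e\Phi)=1$.

Finally $\|\Phi(\e,\theta)\|\le\e^{1/N}$. Thus, with $(\e,\theta)$ as polar coordinates, $\Phi$ extends to a continuous injection of a closed disc that sends the center to $0$. Its image $\mathcal D$ is definable by Lemma~\ref{Flow}(i).
\end{proof}

We now come to the existence theorem.

\begin{theorem}[Periodic orbits near thick minima]\label{Existence}
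If the minimum of $H$ is thick, then every sufficiently low level $\Sigma_\e$ carries a periodic orbit. Moreover, there is $\tau\in(0,+\infty)$ such that
$$T(\e)=\tau\e^{\kappa-1}+o(\e^{\kappa-1})\qquad\text{as }\e\to0^+,$$
and there is an invariant disc $\mathcal D$ as in Theorem~\ref{Dichotomy}.
\end{theorem}

\begin{proof}
There are a constant $C$ and a sequence $\e_k\to0^+$ with $c(\e_k)\le C\e_k^\kappa$. Lemma~\ref{Nearby} gives $e_k\in(\e_k/2,\e_k)$ with
$$T(e_k)\le3C\e_k^{\kappa-1}\le3C\,2^{|\kappa-1|}\,e_k^{\kappa-1}.$$
This is condition (i) of Theorem~\ref{Dichotomy}.
\end{proof}

The next four corollaries give conditions for thickness that involve only the size of $H$.

\begin{corollary}\label{Convex}
If $H\asymp g$ near $0$ for some convex function $g$, then $c(\e)=O(a(\e))$. In particular, the minimum is thick.
\end{corollary}

\begin{proof}
After shrinking $R$, we may assume that $g$ is continuous and convex on $\B_R$, and that $C^{-1}g\le H\le Cg$ there, with $C\ge1$. The set $D=\{z\in\B_R\mid g(z)\le C\e\}$ is compact and convex, and
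$$\Omega_\e\cup\Sigma_\e\subset D\subset\Omega_{M\e},\qquad M=2C^2.$$
Take $z$ and $A$ from Theorem~\ref{John}, and then $r$ and $S$ from Lemma~\ref{Ellipsoid}. Since the open set $\Omega_\e$ lies in $z+A\B_{2n}$, we have $c(\e)\le4n^2\pi r^2$.

Lemma~\ref{Shrink} with $\rho=2n$ gives $\delta>0$, independent of $\e$, such that
$$y+\delta rS\B_1\subset y+\delta A\B_1\subset\Omega_{2\e}\qquad\text{for all }y\in\Sigma_\e.$$
Thus $a(\e)\ge\delta^2r^2$, and $c(\e)\le4n^2\pi\delta^{-2}a(\e)$.
\end{proof}

\begin{corollary}\label{Quasi}
Suppose that $H\asymp\sum_{i=1}^{2n}|\ell_i|^{m_i}$ near $0$, where $\ell_1,\ldots,\ell_{2n}$ is a basis of linear forms and $m_i\ge1$. Then the minimum is thick, and
$$\kappa=\max\Big\{\frac1{m_i}+\frac1{m_j}\ \Big|\ \{\ell_i,\ell_j\}\ne0\Big\}.$$
\end{corollary}

The hypothesis holds when $H$ is \emph{semi-quasihomogeneous} in some linear coordinates. By this we mean that $H$ is the sum of a quasihomogeneous polynomial that is positive outside the origin and of terms of higher weighted degree. The coordinates need not be canonical.

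\begin{proof}
Thickness follows from Corollary~\ref{Convex}. The set $\Omega_\e$ lies between two fixed multiples of the ellipsoid $A_\e\B_1$, where the rows of $A_\e^{-1}$ are the forms $\e^{-1/m_i}\ell_i$. The entries of $A_\e^{-1}JA_\e^{-T}$ are $\e^{-1/m_i-1/m_j}\{\ell_i,\ell_j\}$. By Lemma~\ref{Ellipsoid}, $c(\e)\asymp\e^{\kappa'}$, where $\kappa'$ is the maximum in the statement. Now \eqref{Lower} and the bound $c(\e)=O(a(\e))$ give $\kappa=\kappa'$.
\end{proof}

\begin{corollary}\label{Quartic}
If $\|z\|^4=O(H(z))$ as $z\to0$, then the minimum is thick.
\end{corollary}

\begin{proof}
Let $Q=\nabla^2H(0)$. By Corollary~\ref{Convex}, it suffices to show that $H(z)\asymp\|Qz\|^2+\|z\|^4$.

Let $C>0$ bound the Hessian of $H$ on $\B_R$. For $z$ near $0$,
$$0\le H\big(z-C^{-1}\nabla H(z)\big)\le H(z)-\frac{\|\nabla H(z)\|^2}{2C}.$$
Since $Qz=\nabla H(z)+O(\|z\|^2)$, the hypothesis gives $\|Qz\|^2+\|z\|^4=O(H(z))$.

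Conversely, $\langle Qz,z\rangle=O(\|Qz\|^2)$. The cubic part $H_3$ of $H$ vanishes on $\ker Q$, because $H\ge0$. Hence
$$|H_3(z)|=O(\|Qz\|\,\|z\|^2)=O(\|Qz\|^2+\|z\|^4).$$
The remaining terms of $H$ are $O(\|z\|^4)$.
\end{proof}

In the last corollary the sublevel sets may be far from convex.

\begin{corollary}\label{Transversal}
Let $f=(f_1,\ldots,f_k)$ be a smooth map near $0$ with $\{f_1,f_2\}(0)\ne0$. If $H\asymp\|f\|^m$ for some $m>0$, then the minimum is thick and $\kappa=2/m$.
\end{corollary}

\begin{proof}
Since $f$ is Lipschitz, there is $M\ge1$ such that $z+\e^{1/m}\B_1\subset\Omega_{M\e}$ for all small $\e$ and all $z\in\Sigma_\e$. Lemma~\ref{Shrink} with $y=z$ gives $a(\e)\ge\delta^2\e^{2/m}$.

Near $0$, the set $\{f_1=f_2=0\}$ is a symplectic submanifold of codimension two through the origin. By the relative Darboux theorem, there are smooth canonical coordinates in which it is $\{q_1=p_1=0\}$. The differentials of $f_1$ and $f_2$ are independent, so $q_1^2+p_1^2=O(f_1^2+f_2^2)$. Thus $\Omega_\e$ embeds symplectically in a cylinder of radius $O(\e^{1/m})$, and $c(\e)=O(\e^{2/m})$ by Theorem~\ref{HZ}. These two estimates and \eqref{Lower} prove both assertions.
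\end{proof}

We close the section with the counterpart for high energies.

\begin{theorem}[High energy levels]\label{High}
Let $H\ge0$ be a polynomial on $\R^{2n}$ that tends to $+\infty$ at infinity. Suppose that $H\asymp g$ outside a compact set, for some convex function $g\colon\R^{2n}\to\R$. Then every sufficiently high level of $H$ carries a periodic orbit. Moreover, there are $\kappa\in\mathbb{Q}$ and $\tau\in(0,+\infty)$ such that the shortest period at energy $\e$ is $\tau\e^{\kappa-1}+o(\e^{\kappa-1})$ as $\e\to+\infty$.
\end{theorem}

\begin{proof}
Define $\Omega_\e$, $\Sigma_\e$, $c(\e)$, $a(\e)$ and $T(\e)$ for large $\e$, with $\R^{2n}$ in place of $\B_R$. The levels are compact. For large $\e$ they contain no equilibria, since a polynomial has finitely many critical values. The function $a$ is semi-algebraic, so $a(\e)\asymp\e^\kappa$ as $\e\to+\infty$ for some rational $\kappa$.

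If $z+A\B_1\subset\Omega_{M\e}$, then $P(\xi)=\e^{-1}H(z+A\xi)$ is a polynomial of degree at most $\deg H$ with $0\le P\le M$ on $\B_1$. Hence Lemma~\ref{Family} holds for all large $\e$, with $\lambda=P$ and $G(\xi,P)=P(\xi)$.

The proofs of Lemmas~\ref{Shrink}, \ref{Flow} and \ref{Nearby} now apply with ``large $\e$'' in place of ``small $\e$''. So does the proof of Corollary~\ref{Convex}, because $\{H\le\e\}\subset\{g\le C\e\}\subset\Omega_{2C^2\e}$ for large $\e$. As in Theorem~\ref{Existence}, we get a sequence $e_k\to+\infty$ with $T(e_k)=O(e_k^{\kappa-1})$.

For each $L>0$, the set of large $\e$ with $T(\e)\le L\e^{\kappa-1}$ is definable, so it either contains a half-line or is bounded. Therefore $\e^{1-\kappa}T(\e)$ has a limit at $+\infty$. The sequence $e_k$ shows that this limit is finite, and Lemma~\ref{Flow}(ii) shows that it is positive.
\end{proof}

\section{Examples}\label{Examples}

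Recall that a level $\Sigma_\e$ is of \emph{contact type} if the restriction of $\omega$ to it has a primitive that vanishes nowhere on the vector field $J\nabla H$. The first example shows that Theorem~\ref{Existence} applies beyond the scope of Viterbo's theorem.

\begin{example}\label{NotContact}
Let $n=2$ and $I_j=\frac12(q_j^2+p_j^2)$. For an arbitrary analytic germ $u$, put
$$h=16(I_1-I_2^2)^2+I_2^4,\qquad H=h+(2I_1-3I_2^2)^2(I_1-3I_2^2)^2\,u(z).$$
The Hessian of $H$ at the origin is zero, and $H\asymp q_1^4+p_1^4+q_2^8+p_2^8$. By Corollary~\ref{Quasi}, every low level carries a periodic orbit, and $T(\e)=\tau\e^{-1/2}+o(\e^{-1/2})$.

We claim that no low level is of contact type. The vector field
$$Y=\tfrac14(q_1\partial_{q_1}+p_1\partial_{p_1})+\tfrac18(q_2\partial_{q_2}+p_2\partial_{p_2})$$
satisfies $YH=h+O(h^2)$, which is positive on a punctured neighborhood of $0$. So $\Sigma_\e$ is diffeomorphic to $S^3$. Every primitive of $\omega$ on it therefore has the form $\alpha=\alpha_0+dF$, where $\alpha_0(v)=\frac12\langle Jz,v\rangle$.

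For $s=3/2$ and $s=3$, consider the torus $\Gamma_s=\Sigma_\e\cap\{I_1=sI_2^2\}$. On it $H=h$ and $\nabla H=\nabla h$. Hence $\Gamma_s$ is invariant, and on $\Gamma_s$
$$\alpha_0(J\nabla H)=I_1\frac{\partial h}{\partial I_1}+I_2\frac{\partial h}{\partial I_2}=\big(32(s-1)(s-2)+4\big)I_2^4.$$
This equals $-4I_2^4$ for $s=3/2$ and $68I_2^4$ for $s=3$. At a maximum point of $F$ on $\Gamma_s$ we have $dF(J\nabla H)=0$. So $\alpha(J\nabla H)$ takes both signs on the connected set $\Sigma_\e$, which proves the claim.
\end{example}

\begin{example}
Let $f_3,\ldots,f_k$ be analytic germs vanishing at $0$, with no other common zero on $\{q_1=p_1=0\}$. Let $w$ be an analytic germ with $w(0)>0$. Corollary~\ref{Transversal} applies to
$$H=w\,\big(q_1^4+p_1^4+f_3^4+\cdots+f_k^4\big)$$
and gives $\kappa=1/2$. The linearized system is zero, and the singularities of the $f_j$ are otherwise unrestricted.
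\end{example}

The last example shows that the case $\tau=+\infty$ of Theorem~\ref{Dichotomy} occurs.

\begin{example}\label{Neck}
Let $n=1$ and $H=q^2p^2+q^6+p^6$. Suppose that $z+A\B_1\subset\Omega_{2\e}$. The function $qp$, evaluated at $z+A\xi$, is a quadratic polynomial in $\xi$ that is bounded by $\sqrt{2\e}$ in absolute value on $\B_1$. Its Hessian determinant is $-(\det A)^2$. Hence $\det A=O(\sqrt\e)$, and so $\kappa\ge1/2$.

On the other hand, $\Omega_\e$ contains the set
$$\{|q|\le(\e/4)^{1/6},\ |p|\le(\e/4)^{1/6},\ |qp|\le(\e/4)^{1/2}\},$$
whose area is of order $\sqrt\e\,\log(1/\e)$. Each level is a single periodic orbit, and $T(\e)$ is the derivative of the area of $\Omega_\e$. If $\tau$ were finite, this area would be $O(\e^\kappa)=O(\sqrt\e)$. Thus $\tau=+\infty$, and the minimum is not thick.
\end{example}

\section{Conclusions}

We have shown that every low energy level near a thick minimum of an analytic Hamiltonian carries a periodic orbit, and we have determined the order of the shortest period. This covers all minima comparable to a convex function, among them the semi-quasihomogeneous ones and those of quartic growth. Two questions remain open. The first is whether periodic orbits exist on all low levels when the minimum is not thick and the levels are not of contact type. The second is whether the lower bound of $n$ orbits per level in Weinstein's theorem persists at degenerate minima.

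\end{document}
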